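\documentclass[a4paper,11pt]{article}

\title{Finite presentations for Clifford+$CS$ and Clifford+$T$ circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{theorem}
\usepackage{hyperref}

\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\CS}{\mathit{CS}}
\newcommand{\CX}{\mathit{CX}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\emptyset}{\varnothing}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\qed}{\hspace*{\fill}$\square$}
\newenvironment{proof}{\begin{trivlist}\item\textsc{Proof:}}{\qed\end{trivlist}}
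\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{{\normalfont\theenumi}}

\begin{document}

\maketitle

\begin{abstract}
  Clifford+$T$ and Clifford+$\CS$ are two standard universal gate sets
  for quantum computation.  We show that finitely many rules, each
  involving at most eight qubits, imply every identity between
  Clifford+$\CS$ circuits on any number of qubits, with no use of
  ancillas.  From this we obtain a finite complete equational theory
  for Clifford+$T$ circuits with ancillas.  In contrast, reversible
  Toffoli circuits admit no finite complete ancilla-free theory, and
  nor does any real gate set that expresses the Toffoli gate.  The
  method is adapted from the permutation-based presentations of Brin's
  higher-dimensional Thompson groups.
\end{abstract}

\paragraph{Keywords:} presentations, generators and relations, quantum
circuits, Clifford+$T$, unitary groups, Schur multiplier, permutations

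\paragraph{MSC Classification:} 20F05, 81P68, 19C09, 68Q42

\section{Introduction}
\label{sec:intro}

Artin's presentation of the braid groups has a striking economy.  Once
crossings on disjoint strands are allowed to commute, a single
relation on three strands accounts for every identity between braids,
however many strands there may be.  The same question can be put for
circuits.  Here the strands are wires, the crossings are replaced by
gates from a fixed finite set, and two circuits are regarded as equal
when they compute the same matrix.  A set of rules from which all such
equalities follow is called a \emph{complete equational theory}.

Finite complete theories are known for several gate sets that are not
universal for quantum computation, among them the Clifford
gates~\cite{Selinger} and the CNOT-dihedral gates~\cite{ACR}.  The
most widely used universal gate set is Clifford+$T$, and finding a
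complete theory for its circuits is a well-known problem
(see~\cite{BS-T,CHMPV}).  Bian and Selinger solved it for two
qubits~\cite{BS-T}.  They also gave a presentation for Clifford+$\CS$
circuits on three qubits~\cite{BS-CS}, and Amy, Ross and Wesley did
the same for Toffoli--Hadamard circuits~\cite{ARW}.

The results for arbitrarily many qubits are of a different nature.
The ZX-calculus is complete for Clifford+$T$~\cite{JPV}, but its
derivations pass through diagrams that are not circuits.  Other
axiomatizations enlarge the language by direct sums or by an operator
that adds a control to any circuit~\cite{CHKS,CHKRS,HKL}, so that one
axiom stands for infinitely many identities between circuits.  For
gates with continuous parameters, a complete theory was found by
Cl\'ement, Heurtel, Mansfield, Perdrix and Valiron~\cite{CHMPV}.  In
that setting rules on boundedly many qubits suffice when ancillas are
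available~\cite{CDPV}, but not otherwise~\cite{CDP}.  Cl\'ement has
since treated the real Clifford+$\mathit{CH}$ gates without
ancillas~\cite{Clement}.  Presentations for classical circuits were
studied by Lafont~\cite{Lafont}, and a finite theory for Toffoli
circuits with ancillas was given by Cockett and Comfort~\cite{CC}.  As
far as we are aware, no finite complete theory has been given for the
circuits over any universal quantum gate set.

In this article we show that such theories exist.  The idea comes from
Quick's presentations for the higher-dimensional Thompson
groups~$nV$~\cite{Quick}, which build on work of Bleak and
Quick~\cite{BQ}.  There one starts from a large presentation whose
generators are transpositions of addresses.  It is made finite by
fixing a symmetric group on a bounded set of addresses, defining the
other generators as conjugates of a few standard ones, checking that
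the choice of conjugator is immaterial, and using ``split relations''
to recover the generators with short addresses.  For us, the large
presentation is Bian and Selinger's presentation of the unitary groups
over~$\Z[\frac12,i]$ by two-level matrices~\cite{BS-U}.  The split
relation says that a gate is the product of its two controlled
versions.  A new difficulty is that the number of wires is fixed, so
addresses cannot be lengthened by conjugation.  We lengthen them by
commutators instead, and this brings in a Schur multiplier.  The
multiplier vanishes for Clifford+$\CS$ circuits, while for real gates
a spin cover gives a genuine obstruction.

\subsection{Notation}

Matrices act on row vectors, so products are read from left to right
as circuits are.  We put $g^{h} = h^{-1}gh$ and $[g,h] = g^{-1}g^{h}$.
A group is \emph{superperfect} if it is perfect and its Schur
multiplier $H_{2}(\,\cdot\,,\Z)$ is trivial.

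A finite set~$W$ of \emph{wires} determines a complex vector space
with basis indexed by~$\{0,1\}^{W}$.  A \emph{circuit} on~$W$ is a
word whose letters are gates placed on tuples of distinct wires.  Its
\emph{matrix} is the product of these gates, each tensored with the
identity on the other wires.  The \emph{Clifford+$\CS$} gates are
\[
K = \frac{1}{1+i} \begin{pmatrix} 1&1\\ 1&-1 \end{pmatrix}, \qquad
S = \diag(1,i), \qquad \CS = \diag(1,1,1,i).
\]
With $\omega = e^{\pi i/4}$, the \emph{Clifford+$T$} gates are
$H = \omega K$, $T = \diag(1,\omega)$ and the controlled-NOT
gate~$\CX$.  All these gates have finite order, so every circuit~$C$
has an inverse circuit~$C^{-1}$.

A \emph{rule} is a pair of circuits on the same wires that have the
same matrix.  To apply it, we place its wires on any distinct wires
and replace an occurrence of one side, as a subword, by the other.  We
may always interchange adjacent gates on disjoint sets of wires.  Two
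circuits on~$W$ are \emph{equivalent} if these moves transform one
into the other, and a set of rules is \emph{complete} if, for
every~$W$, circuits on~$W$ with the same matrix are equivalent.  No
wires may be added during a derivation.  (Crossings of wires are often
built into the syntax.  This does not affect questions of finiteness,
since a crossing may be treated as a gate subject to finitely many
further rules.)

Sometimes certain wires are declared to be \emph{ancillas}, meaning
that they carry~$0$ at the input.  Two circuits \emph{agree} if they
have the same effect on each basis vector in which every ancilla
is~$0$.  A \emph{null circuit} is a circuit with a distinguished wire
whose matrix fixes every basis vector having~$0$ on that wire.  An
\emph{ancilla rule} allows one specified null circuit to be inserted
or deleted, provided that its distinguished wire is placed on an
ancilla on which no earlier gate acts.  In other words, it is an
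equation between two circuits that begin by preparing a wire in the
state~$0$.  All these moves take a circuit to one that agrees with it.

Throughout, $R = \Z[\frac12,i]$.  For a finite set~$J$, let $\U(J)$ be
the group of unitary matrices over~$R$ with rows and columns indexed
by~$J$, and let $\SU(J)$ be the subgroup of determinant~$1$.  If
$J \subseteq J'$, we embed $\U(J)$ in~$\U(J')$ by fixing the other
basis vectors.  We write $\U_{N}$ and~$\SU_{N}$ when only the size~$N$
of~$J$ matters.  The elements of~$R$ of modulus~$1$ are the powers
of~$i$, so $\SU(J)$ has index~$4$ in~$\U(J)$.  Finally, $G(W)$ is the
group of matrices of Clifford+$\CS$ circuits on~$W$.

\subsection{Statement of results}

Our main theorem is proved in Section~\ref{sec:CS}, after some
preparation in Section~\ref{sec:unitary}.

\begin{thm}
  \label{thm:CS}
  There is a finite complete set of rules for Clifford+$\CS$ circuits
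  in which each rule involves at most eight wires.
\end{thm}

In Section~\ref{sec:T} we combine this with a catalytic embedding, in
the sense of Amy et al.~\cite{Catalytic}, to deal with Clifford+$T$.

\begin{thm}
  \label{thm:T}
  There is a finite set of rules and ancilla rules for Clifford+$T$
  circuits, each involving at most eight wires, with the following
  properties.
  \begin{enumerate}
  \item Two circuits on the same wires that have the same matrix
    become equivalent when one unused ancilla is adjoined.
  \item Two circuits on the same set of at least four wires, some of
    which are ancillas, that agree become equivalent when one further
    unused ancilla is adjoined.
  \end{enumerate}
\end{thm}

A circuit on fewer than four wires can be padded with unused ancillas.
Thus, if one may create and discard an unused ancilla,
Theorem~\ref{thm:T} is a finite complete equational theory for
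Clifford+$T$ circuits with ancillas.

Theorem~\ref{thm:CS} depends on the gates being complex, as we show in
Section~\ref{sec:real}.

\begin{thm}
  \label{thm:real}
  Consider a finite set of real orthogonal gates such that the Toffoli
  gate, possibly tensored with an identity matrix, is the matrix of a
  circuit.  Then no set of rules on boundedly many wires is complete.
  In particular, there is no finite complete set of rules for
  reversible circuits in the NOT, controlled-NOT and Toffoli gates,
  nor for Toffoli--Hadamard circuits.
\end{thm}

\paragraph{Remarks:} The rules in Theorem~\ref{thm:CS} are the
relations of finite presentations of the groups~$G(W)$ for
$|W| \leq 8$.  They can in principle be computed from
Theorem~\ref{thm:BS} by the Reidemeister--Schreier process, but the
resulting list is very long and we have not tried to shorten it.  We
do not know whether the ancilla in Theorem~\ref{thm:T}(i) can be
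dispensed with.  To apply the argument of Section~\ref{sec:CS}
directly to Clifford+$T$ one would need an analogue of
Proposition~\ref{prop:SU} over the ring~$\Z[\frac12,\omega]$, and we
have not proved one.

\section{The unitary groups over \boldmath$\Z[\frac12,i]$}
\label{sec:unitary}

Put $D = \diag(i,1)$ and $X = \left( \begin{smallmatrix} 0&1\\ 1&0
\end{smallmatrix} \right)$.  For $g \in \U_{2}$ and distinct indices
$a,b \in J$, let $g_{ab} \in \U(J)$ be the \emph{two-level matrix}
that acts as~$g$ on the basis vectors $a$ and~$b$, in that order, and
fixes the others.  We abbreviate the matrix~$D_{ab}$ to~$D_{a}$.

\begin{thm}[Bian--Selinger~\cite{BS-U}]
  \label{thm:BS}
  If $|J| \geq 2$, then $\U(J)$ is generated by the matrices $D_{a}$,
  $X_{ab}$ and~$K_{ab}$.  If $|J| \geq 4$, then $\U(J)$ is presented
  by the generators~$g_{ab}$ and the relations
  \begin{gather}
    g_{ab} h_{ab} = (gh)_{ab}, \qquad g_{ba} = (g^{X})_{ab}, \qquad
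    D_{ab} = D_{ac}, \qquad (g_{ab})^{X_{bc}} = g_{ac},
    \label{rel:conj} \\
    [g_{ab},h_{cd}] = 1, \qquad
    [K_{ab}K_{cd} , K_{ac}K_{bd}] = 1,
    \label{rel:comm}
  \end{gather}
  where $g,h \in \U_{2}$ and $a,b,c,d$ are distinct indices.
\end{thm}

We have restated the theorem with a larger generating set.  Each
relation listed in~\cite{BS-U} either involves at most two indices,
or describes conjugation by some~$X_{bc}$, or says that generators
with disjoint indices commute, or is the second relation
in~\eqref{rel:comm}.  Hence that list follows from \eqref{rel:conj}
and~\eqref{rel:comm}.

We also use three standard facts about Schur multipliers
(see~\cite{Brown}).  A group has trivial multiplier if all its central
extensions by~$\C^{\times}$ split, and conversely.  A finite direct
product of superperfect groups is superperfect.  A surjection with
central kernel from a perfect group onto a superperfect group is an
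isomorphism.

\begin{lemma}
  \label{lem:gen}
  \begin{enumerate}
  \item The group~$\U_{2}$ is finite, is generated by $D$ and~$D^{K}$,
    has trivial Schur multiplier and has derived subgroup~$\SU_{2}$.
  \item If $\{a,b\}$ ranges over the edges of a connected graph with
    vertex set~$J$, where $|J| \geq 2$, then the groups $\SU(\{a,b\})$
    generate~$\SU(J)$.
  \item If $|J| \geq 3$, then $\SU(J)$ is perfect and is generated by
    the groups~$\SU(J')$ with $J' \subseteq J$ and $|J'| = 3$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i)~The group $\langle D, D^{K} \rangle$ contains $(D^{K})^{2} =
  -X$.  It therefore contains $S = D^{X}$, the scalar $DS = i$, and
  $S^{K} = i(D^{K})^{-1}$.  Since $S \, S^{K} S = iK$, it contains
  $X$ and~$K$, and so equals~$\U_{2}$.  This is the complex reflection
  group of order~$96$ with presentation $\langle\, s,t \mid s^{4} = 1,
  \; sts = tst \,\rangle$; see~\cite{Coxeter}.  A finite group with as
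  many relations as generators has trivial multiplier.  The
  abelianization has order~$4$, so it is given by the determinant.

  (ii)~The group~$\SU_{2}$ contains $\left( \begin{smallmatrix} 0&1\\
  -1&0 \end{smallmatrix} \right)$ and $\diag(i,-i)$.  Conjugating by
  copies of the first matrix, we find that the subgroup~$N$ in
  question contains $\SU(\{a,b\})$ for every pair $a \neq b$.  Hence
  $N$~is normalized by the diagonal matrices and contains those of
  determinant~$1$.  Since $\U_{2} = \SU_{2} \langle D \rangle$, each
  element of~$\U(J)$ is the product of an element of~$N$ and a
  diagonal matrix.  Therefore $N = \SU(J)$.

  (iii)~By~(i), the group~$\U_{3}$ is generated by conjugates of a
  single element of order~$4$, so its abelianization has order at
  most~$4$.  As $\U_{3} = \SU_{3} \times \langle iI \rangle$, the
  group~$\SU_{3}$ is perfect.  Now apply~(ii).
\end{proof}

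\begin{lemma}
  \label{lem:H2}
  If $|J| \geq 4$, then $\U(J)$ has trivial Schur multiplier.
\end{lemma}

\begin{proof}
  Let $E$ be a central extension of~$\U(J)$ by~$\C^{\times}$.  For
  commuting $g,h \in \U(J)$, write $\langle g,h \rangle \in
  \C^{\times}$ for the commutator of any lifts of $g$ and~$h$.  This
  is multiplicative in each variable and invariant under simultaneous
  conjugation.  By Lemma~\ref{lem:gen}(i), $E$~splits over each
  subgroup~$\U(\{a,b\})$, so
  \begin{equation}
    \langle D_{a}, D_{b} \rangle = 1 \qquad \text{for all $a,b \in J$.}
    \label{eq:diag}
  \end{equation}

  Fix two indices $1,2 \in J$ and a homomorphism $s \colon \U_{2} \to
  E$ lifting $g \mapsto g_{12}$.  The centralizer of~$D_{1}$ is
  $\langle D_{1} \rangle \times \U(J \setminus \{1\})$, and the second
  factor is generated by its conjugates of~$D_{2}$.  Hence
  $\langle D_{1},h \rangle = 1$ for every~$h$ in this centralizer.  It
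  follows that the conjugacy class of~$s(D)$ in~$E$ maps bijectively
  onto the conjugacy class of~$D_{1}$.  Each conjugate of~$D_{1}$ thus
  has a \emph{preferred lift}, and conjugates of preferred lifts are
  preferred.

  Conjugating~$s$ by a lift of a permutation matrix, we obtain a
  homomorphism $s_{ab} \colon \U_{2} \to E$ that sends each
  conjugate~$g$ of~$D$ to the preferred lift of~$g_{ab}$.  This
  property determines~$s_{ab}$, because the conjugates of~$D$
  generate~$\U_{2}$.  Consequently the elements~$s_{ab}(g)$ satisfy
  the relations~\eqref{rel:conj}.

  For~\eqref{rel:comm}, note that $g_{ab}g_{cd}$ and~$h_{ac}h_{bd}$
  commute for all $g,h \in \U_{2}$, since on the four indices involved
  they are $I \otimes g$ and~$h \otimes I$.  The functions
  \[
  (g,h) \mapsto \langle g_{ab}, h_{cd} \rangle \qquad\text{and}\qquad
  (g,h) \mapsto \langle g_{ab}g_{cd}, h_{ac}h_{bd} \rangle
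  \]
  are multiplicative in each variable.  As $D$~generates the
  abelianization of~$\U_{2}$, they are determined by their values
  at~$(D,D)$, and these are trivial by~\eqref{eq:diag}.  So the
  elements~$s_{ab}(g)$ also satisfy~\eqref{rel:comm}, and $E$~splits
  by Theorem~\ref{thm:BS}.
\end{proof}

\begin{prop}
  \label{prop:SU}
  Let $\Omega$ be a finite set with $|\Omega| \geq 5$.
  \begin{enumerate}
  \item Let $\Gamma$ be a group.  Suppose that homomorphisms
    $\theta_{J} \colon \SU(J) \to \Gamma$ are given for all $J
    \subseteq \Omega$ with $3 \leq |J| \leq 5$, and that $\theta_{J'}$
    extends~$\theta_{J}$ whenever $J \subseteq J'$.  Then there is a
    homomorphism $\theta \colon \SU(\Omega) \to \Gamma$ that
    extends~$\theta_{J}$ whenever $|J| = 3$.
  \item The group~$\SU(\Omega)$ is superperfect.
  \end{enumerate}
\end{prop}

\begin{proof}
  (i)~Fix $o \in \Omega$.  Apply the Reidemeister--Schreier process to
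  the presentation in Theorem~\ref{thm:BS}, using the transversal
  $\{1,D_{o},D_{o}^{2},D_{o}^{3}\}$.  The resulting generators
  of~$\SU(\Omega)$ are the matrices $D_{o}^{k} \, g_{ab} \,
  D_{o}^{-l}$ of determinant~$1$.  Define~$\theta$ on such a generator
  by using~$\theta_{J}$ for any set~$J$ of size~$3$ containing $a$,
  $b$ and~$o$.  Two choices of~$J$ have a union of size at most~$4$,
  so they give the same value.

  Each relation in Theorem~\ref{thm:BS} involves at most four indices.
  Hence the letters of each Reidemeister--Schreier relator all lie in
  one group~$\SU(J)$ with $3 \leq |J| \leq 5$, and $\theta$~agrees
  with~$\theta_{J}$ on them.  Therefore $\theta$~respects the
  relators.  If $|J| = 3$, then by Schreier's lemma $\SU(J \cup
  \{o\})$ is generated by those of our generators for which $a,b \in J
  \cup \{o\}$.  Thus $\theta$~extends $\theta_{J \cup \{o\}}$, and
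  hence~$\theta_{J}$.

  (ii)~The group is perfect by Lemma~\ref{lem:gen}(iii).  Since
  $\U_{5} = \SU_{5} \times \langle iI \rangle$, Lemma~\ref{lem:H2}
  shows that $\SU_{5}$ has trivial multiplier.  A central extension
  of~$\SU(\Omega)$ by~$\C^{\times}$ therefore splits over~$\SU(J)$
  whenever $3 \leq |J| \leq 5$.  These groups are perfect, so the
  splittings are unique and hence compatible.  By~(i) and
  Lemma~\ref{lem:gen}(iii), they extend to a splitting
  over~$\SU(\Omega)$.
\end{proof}

The following description of~$G(W)$ is due to Amy, Glaudell and
Ross~\cite{AGR}.  We include a short proof.

\begin{lemma}
  \label{lem:G}
  Let $W$ be a non-empty set of wires and put $\Omega = \{0,1\}^{W}$.
  Then $G(W) = \U(\Omega)$ if $|W| \leq 2$, \ $G(W) \geq \SU(\Omega)$
  if $|W| = 3$, and $G(W) = \SU(\Omega)$ if $|W| \geq 4$.  In
  particular, $G(W)$ is finitely presented.
\end{lemma}

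\begin{proof}
  We view~$\Omega$ as the vertex set of a cube.  We have $K^{2} = -i$
  and $D = iS^{-1}$, so $D \in \langle K,S \rangle$, and
  Lemma~\ref{lem:gen}(i) gives the result for one wire.  Likewise $S$
  and~$S^{K}$ generate~$\U_{2}$.  On two wires, $\CS$~and its
  conjugate by~$K$ therefore generate the controlled version of every
  element of~$\U_{2}$.  Conjugating by~$X$ gates, we obtain the
  two-level matrices along each edge of the square, and these
  generate~$\U_{4}$.

  On three wires, take the commutator of two elements of~$\U_{2}$ that
  act on one wire and are controlled by the two other wires,
  respectively.  Such commutators generate $\SU(\{a,b\})$ for each
  edge $\{a,b\}$ of the cube, so Lemma~\ref{lem:gen}(ii) applies.  In
  particular, every element of~$\SU_{4}$ with one control is
  available.  As $\SU_{4}$ is perfect, on four or more wires iterated
  commutators of these generate~$\SU(F)$ for each two-dimensional
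  face~$F$, and Lemma~\ref{lem:gen}(ii) applies again.  On four or
  more wires the determinant of each gate is a power of~$i^{4} = 1$.

  Finally, $G(W)$ has finite index in~$\U(\Omega)$, which is finitely
  presented by Theorem~\ref{thm:BS} and Lemma~\ref{lem:gen}(i).
\end{proof}

\section{A finite presentation for Clifford+\boldmath$\CS$ circuits}
\label{sec:CS}

We now prove Theorem~\ref{thm:CS}.  For each $r \leq 8$, use
Lemma~\ref{lem:G} to choose a finite presentation of the group of
circuits on $r$~wires, with the placed gates as generators.  Include
the relations $K^{8} = S^{4} = \CS^{4} = 1$ and use them to write
every relation without inverses.  These relations are our rules.

The equivalence classes of circuits on~$W$ form a group~$\Gamma(W)$,
and passing to matrices gives a surjection $\pi \colon \Gamma(W) \to
G(W)$.  We show by induction on~$|W|$ that $\pi$~is an isomorphism.

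\paragraph{Base Step:} If $|W| \leq 8$, this holds by the choice of
the rules.

\paragraph{Induction, Stage~1:} Suppose that $|W| \geq 9$ and write
$\Gamma = \Gamma(W)$.  For each proper subset $I \subset W$, the
inductive hypothesis identifies~$G(I)$ with a subgroup of~$\Gamma$ on
which $\pi$~is injective.  These identifications are compatible with
inclusions.  We may therefore verify a relation in~$\Gamma$ by
multiplying matrices, provided that all its terms lie in one
such~$G(I)$.

Partition the wires as $W = P \cup Q \cup W_{0}$, where $|P| = 4$, \
$|Q| = 3$ and $|W_{0}| \geq 2$.  The group $L = G(Q \cup W_{0})$ is
superperfect, by Lemma~\ref{lem:G} and Proposition~\ref{prop:SU}(ii).
For $F \subseteq \{0,1\}^{P}$ and $h \in L$, let $F.h$ denote the
matrix that applies~$h$ to the wires $Q \cup W_{0}$ when the values on
the wires~$P$ lie in~$F$, and does nothing otherwise.

Suppose that membership of~$F$ does not depend on the wire $j \in P$.
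Then $F.h \in G(W \setminus \{j\})$ by Lemma~\ref{lem:G}, so we may
regard~$F.h$ as an element of~$\Gamma$.  If $F$ is also independent of
$k \in P$, then $F.h \in G(W \setminus \{j,k\})$, so this element does
not depend on the choice of~$j$.  Let $M \leq \Gamma$ be generated by
all these elements.  If $F$ and~$F'$ are independent of a common wire,
then
\begin{equation}
  [F.h, F'.h'] = (F \cap F').[h,h'].
  \label{eq:commutator}
\end{equation}
Call a set $\{ x \mid x_{j} = c \}$ a \emph{half-cube}.  Since $L$~is
perfect, \eqref{eq:commutator}~shows that $M$~is generated by the
elements~$F.h$ with $F$~a half-cube.  Similarly, $\pi(M)$~is the full
direct power~$L^{16}$, with one factor for each $x \in \{0,1\}^{P}$.

\begin{lemma}
  \label{lem:split}
  The restriction of~$\pi$ to~$M$ is injective.
\end{lemma}

\begin{proof}
  For $j \in P$ and $c \in \{0,1\}$, let $N_{j}^{c}$ be generated by
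  the elements~$F.h$ for which $F$~is a face of~$\{0,1\}^{P}$ of
  codimension $1$ or~$2$ lying in the half-cube $x_{j} = c$.  A face
  of codimension~$3$ in this half-cube is the intersection of two such
  faces.  By~\eqref{eq:commutator}, the corresponding elements also
  lie in~$N_{j}^{c}$.

  Let $F.h$ be a generator of~$N_{j}^{c}$ and let $F'$ be a half-cube.
  Together $F$ and~$F'$ depend on at most three of the four wires
  in~$P$, so
  \[
  (F.h)^{F'.h'} = \bigl( (F \cap F').h^{h'} \bigr) \,
  \bigl( (F \setminus F').h \bigr) \in N_{j}^{c}.
  \]
  Thus $N_{j}^{c}$ is normal in~$M$.  A generator of~$N_{j}^{0}$ and a
  generator of~$N_{j}^{1}$ also depend on at most three wires in~$P$,
  and their matrices commute.  Hence $[N_{j}^{0},N_{j}^{1}] = 1$.
  Splitting each half-cube according to the value of~$x_{j}$ shows
  that $M = N_{j}^{0}N_{j}^{1}$.

  For $x \in \{0,1\}^{P}$, put $N_{x} = \bigcap_{j \in P}
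  N_{j}^{x_{j}}$.  The group~$M$ is perfect, being generated by copies
  of~$L$.  Numbering the wires in~$P$ from $1$ to~$4$, we have
  \[
  M = [N_{1}^{0}N_{1}^{1}, N_{2}^{0}N_{2}^{1}, N_{3}^{0}N_{3}^{1},
  N_{4}^{0}N_{4}^{1}] = \prod_{x} \, [N_{1}^{x_{1}}, N_{2}^{x_{2}},
  N_{3}^{x_{3}}, N_{4}^{x_{4}}],
  \]
  so the normal subgroups~$N_{x}$ generate~$M$.

  Let $F$ be a half-cube with complement~$\bar{F}$.  If $x \notin F$,
  then $F.h$ centralizes~$N_{x}$.  If $x \in F$, then $\bar{F}.h$
  centralizes~$N_{x}$, and the split relation $h = (F.h)(\bar{F}.h)$
  shows that $F.h$ acts on~$N_{x}$ as the uncontrolled element~$h$
  does.  It follows that every $g \in M$ acts on~$N_{x}$ as
  conjugation by the $x$-coordinate of $\pi(g) \in L^{16}$.  In
  particular, $M \cap \ker\pi$ is central in~$M$.  As $M$~is perfect
  and $L^{16}$ is superperfect, this intersection is trivial.
\end{proof}

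For $x \in \{0,1\}^{P}$ and $h \in L$, we can now define $x.h \in
\Gamma$ to be the unique element of~$M$ with matrix~$\{x\}.h$.  If
$F_{1},\dots,F_{4}$ are the four half-cubes containing~$x$, then
Lemma~\ref{lem:split} gives
\begin{equation}
  x.[h_{1},h_{2},h_{3},h_{4}] =
  [F_{1}.h_{1}, F_{2}.h_{2}, F_{3}.h_{3}, F_{4}.h_{4}]
  \qquad\text{and}\qquad h = \prod_{x} x.h.
  \label{eq:fullcontrol}
\end{equation}

\paragraph{Induction, Stage~2:} An \emph{address} is an element
$(x,y)$ of $\Delta = \{0,1\}^{P} \times \{0,1\}^{Q}$.  The eight
addresses with first entry~$x$ form the \emph{fibre} over~$x$.  For a
set $Z \subseteq \Delta$, put $\hat{Z} = Z \times \{0,1\}^{W_{0}}$,
and use the same notation for subsets of~$\{0,1\}^{Q}$.

Fix a wire $d \in W_{0}$ and put $W' = W \setminus \{d\}$.  A
permutation of~$\Delta$, tensored with the identity on the non-empty
set of wires $W_{0} \setminus \{d\}$, has determinant~$1$.  Hence we
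may regard $\Sym(\Delta)$ as a subgroup of~$G(W')$, and so
of~$\Gamma$.

\begin{lemma}
  \label{lem:perm}
  \begin{enumerate}
  \item A transposition of two addresses in the fibre over~$x$ lies
    in~$x.L$.
  \item Let $Y$ be a non-empty proper subset of~$\{0,1\}^{Q}$ and let
    $g \in \SU(\hat{Y}) \leq L$.  Then $x.g$ commutes with every
    element of~$\Sym(\Delta)$ that fixes $\{x\} \times Y$ pointwise.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i)~The group $L' = G(Q \cup W_{0} \setminus \{d\})$ is perfect and
  contains all permutations of~$\{0,1\}^{Q}$.  If $h \in L'$ and $F$
  is a half-cube, then $F.h \in G(W')$.
  By~\eqref{eq:fullcontrol}, $x.L' \leq G(W')$.  Our transposition has
  the same matrix as some element of~$x.L'$, and $\pi$~is injective
  on~$G(W')$, so the two are equal.

  (ii)~Put $\Delta' = \Delta \setminus (\{x\} \times Y)$.  By~(i) and
  Lemma~\ref{lem:split}, $x.g$ commutes with each transposition of two
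  addresses of~$\Delta'$ that lie in the same fibre.

  Choose a spare value $y_{0} \in \{0,1\}^{Q} \setminus Y$.  For $j
  \in P$, let $\tau_{j} \in \Sym(\Delta)$ change the value on wire~$j$
  when the wires~$Q$ carry~$y_{0}$, and fix all other addresses.  Let
  $F$ be a half-cube depending on the wire~$k$, and let $g' \in
  \SU(\hat{Y})$.  Both $\tau_{j}$ and~$F.g'$ lie in $G(\{j,k\} \cup Q
  \cup W_{0})$, and their matrices have disjoint supports, so they
  commute in~$\Gamma$.  Since $\SU(\hat{Y})$ is perfect,
  \eqref{eq:fullcontrol}~expresses~$x.g$ as a product of such
  elements~$F.g'$.  Hence $\tau_{j}$ commutes with~$x.g$.

  It remains to check that these permutations
  generate~$\Sym(\Delta')$.  Suppose that $x'$ and~$x''$ differ only
  on the wire~$j$, and label them so that $x'' \neq x$.  Take $y_{1}
  \neq y_{0}$.  Conjugating the transposition of $(x'',y_{0})$
  and~$(x'',y_{1})$ by~$\tau_{j}$ gives the transposition of
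  $(x',y_{0})$ and~$(x'',y_{1})$.  The transpositions now obtained
  form a connected graph on~$\Delta'$, as required.
\end{proof}

Let $\Delta_{0}$ be the fibre over $0 = (0,0,0,0)$.  Suppose that $Z
\subseteq \Delta$ with $1 \leq |Z| \leq 7$, and let $g \in
\SU(\hat{Z})$.  Choose $\sigma \in \Sym(\Delta)$ with $Z\sigma
\subseteq \Delta_{0}$.  The matrix~$g^{\sigma}$ equals~$\{0\}.h$ for a
unique $h \in L$, and we define
\begin{equation}
  \theta_{Z}(g) = (0.h)^{\sigma^{-1}} \in \Gamma.
  \label{eq:theta}
\end{equation}

\begin{lemma}
  \label{lem:welldef}
  The element~$\theta_{Z}(g)$ does not depend on the choice
  of~$\sigma$.
\end{lemma}

\begin{proof}
  Let $\sigma'$ be another choice, with corresponding element $h' \in
  L$.  Choose a permutation~$\kappa$ supported on~$\Delta_{0}$ that
  agrees with~$\sigma^{-1}\sigma'$ on~$Z\sigma$.  Then
  $\sigma^{-1}\sigma' = \rho\kappa$, where $\rho$~fixes~$Z\sigma$
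  pointwise.  As $Z\sigma$ is a proper subset of~$\Delta_{0}$,
  Lemma~\ref{lem:perm}(ii) gives
  \[
  (0.h)^{\sigma^{-1}\sigma'} = (0.h)^{\kappa}.
  \]
  The right-hand side lies in~$M$ by Lemma~\ref{lem:perm}(i), and its
  matrix is~$g^{\sigma'}$.  It therefore equals~$0.h'$, by
  Lemma~\ref{lem:split}.  Conjugating by~$(\sigma')^{-1}$ completes
  the proof.
\end{proof}

It follows that each~$\theta_{Z}$ is a homomorphism with
$\pi(\theta_{Z}(g)) = g$, that $\theta_{Z'}$ extends~$\theta_{Z}$ when
$Z \subseteq Z'$, and that the conjugacy relation
\begin{equation}
  \theta_{Z}(g)^{\sigma} = \theta_{Z\sigma}(g^{\sigma})
  \label{eq:equivariant}
\end{equation}
holds for every $\sigma \in \Sym(\Delta)$.

\paragraph{Completing the induction:} A set~$J$ of at most five basis
vectors lies in~$\hat{Z}$ for some $Z$ with $|Z| \leq 5$.  Restricting
the maps~$\theta_{Z}$ to the groups~$\SU(J)$ therefore gives a family
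as in Proposition~\ref{prop:SU}(i).  We obtain a homomorphism
\[
\theta \colon G(W) = \SU(\{0,1\}^{W}) \to \Gamma.
\]
By Lemma~\ref{lem:gen}(iii), it extends every~$\theta_{Z}$, its image
is generated by the images of the~$\theta_{Z}$, and $\pi(\theta(g)) =
g$ for all~$g$.  To see that $\pi$~is an isomorphism, it is enough to
show that the image~$\Theta$ of~$\theta$ is all of~$\Gamma$.

Taking $Z \subseteq \Delta_{0}$ and $\sigma = 1$ in~\eqref{eq:theta},
and using Lemma~\ref{lem:gen}(iii) for the group~$L$, we find that
$0.L \leq \Theta$.  Hence $\Theta$~contains a transposition, by
Lemma~\ref{lem:perm}(i).  By~\eqref{eq:equivariant}, $\Theta$~is
normalized by~$\Sym(\Delta)$, and so $\Sym(\Delta) \leq \Theta$.

An $X$~gate on a wire in~$P$ belongs to~$\Sym(\Delta)$.  It
conjugates~$F.h$, for $F$~a half-cube, to another element of that
form, since this calculation involves at most two wires in~$P$.  These
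gates therefore normalize~$M$, and by Lemma~\ref{lem:split} they
permute the subgroups~$x.L$ transitively.  So $\Theta$~contains
every~$x.L$.  The split relation in~\eqref{eq:fullcontrol} then
gives $L \leq \Theta$.

Finally, any gate can be moved onto the wires $Q \cup W_{0}$ by
conjugating by at most two swaps, each exchanging a wire in~$P$ with a
wire in~$Q$.  This calculation involves at most four wires, and the
swaps lie in~$\Sym(\Delta)$.  Hence $\Theta$~contains every gate, and
$\Theta = \Gamma$.  This finishes the induction and proves
Theorem~\ref{thm:CS}.

\section{Clifford+\boldmath$T$ circuits}
\label{sec:T}

In this section we prove Theorem~\ref{thm:T}.  The embedding~$\Phi$
below is a catalytic embedding as introduced in~\cite{Catalytic}.
Such embeddings have been used to transfer completeness in other
calculi; see~\cite{CHKRS,KRW}.

We have $S = T^{2}$, \ $\omega = (SH)^{3}$ and $K = \omega^{-1}H$.
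Also $\CS$ is the matrix of the circuit $T_{1} T_{2} \, \CX \,
T_{2}^{-1} \, \CX$.  We may thus treat each Clifford+$\CS$ gate as an
abbreviation for a Clifford+$T$ circuit on the same wires.  Our rules
are those of Theorem~\ref{thm:CS}, read in this way, together with
$H^{2} = T^{8} = \CX^{2} = 1$.

Put
\[
\Lambda = \begin{pmatrix} 0&i\\ 1&0 \end{pmatrix}
\qquad\text{and}\qquad \chi = \frac{1}{\sqrt{2}} \, (1,\omega).
\]
Then $\Lambda^{2} = iI$ and $\chi\Lambda = \omega\chi$.  Hence $a +
b\omega \mapsto aI + b\Lambda$, for $a,b \in R$, is a ring
homomorphism from $\Z[\frac12,\omega] = R \oplus R\omega$ to the $2
\times 2$ matrices over~$R$.  Applying it to each entry gives a
multiplicative map~$\Phi$ from matrices over~$\Z[\frac12,\omega]$ on
the wires~$W$ to matrices over~$R$ on the wires $W \cup \{c\}$, where
$c$~is a new wire.  For each vector~$v$ and matrix~$g$,
\begin{equation}
  (v \otimes \chi) \, \Phi(g) = vg \otimes \chi.
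  \label{eq:catalyst}
\end{equation}
The matrices $\Phi(H) = K \otimes \Lambda$, \ $\Phi(T) =
\diag(I,\Lambda)$ and $\Phi(\CX) = \CX \otimes I$ each act as an
element of~$\U_{4}$ on two wires.  By Lemma~\ref{lem:G}, we can fix a
Clifford+$\CS$ circuit for each of them.  Substituting these for the
gates of a Clifford+$T$ circuit~$C$ gives a Clifford+$\CS$
circuit~$\Phi(C)$, whose matrix is the image under~$\Phi$ of the
matrix of~$C$.

Let $B$ be the circuit~$HT$ on the wire~$c$, which sends the basis
vector~$0$ to~$\chi$.  We use six ancilla rules, given by the
following null circuits.
\begin{enumerate}
  \renewcommand{\theenumi}{A\arabic{enumi}}
  \renewcommand{\labelenumi}{\theenumi.}
\item \label{rule:cat} For $g \in \{H,T,\CX\}$, the circuit $B \,
  \Phi(g) \, g^{-1} B^{-1}$, with distinguished wire~$c$.  This is
  null by~\eqref{eq:catalyst}.
\item \label{rule:control} For $g \in \{K,S,\CS\}$, a Clifford+$\CS$
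  circuit on five wires whose matrix is~$g$ controlled by the
  distinguished wire.  This matrix has determinant~$1$, so such a
  circuit exists by Lemma~\ref{lem:G}.
\end{enumerate}

\begin{lemma}
  \label{lem:cat}
  Let $C$ be a Clifford+$T$ circuit on~$W$.  If $c$~is adjoined as an
  ancilla, then $C$~is equivalent to $B \, \Phi(C) \, B^{-1}$.
\end{lemma}

\begin{proof}
  Write $C = g_{1} \dots g_{m}$ and append~$BB^{-1}$.  Suppose that we
  have reached the circuit
  \[
  g_{1} \dots g_{k} \, B \, \Phi(g_{k+1} \dots g_{m}) \, B^{-1}
  \]
  with $k \geq 1$.  As $B$ and~$g_{k}$ act on disjoint wires, we may
  replace~$g_{k}B$ by~$Bg_{k}$.  No gate before this~$B$ acts on~$c$,
  so we may insert in front of it the null circuit~\ref{rule:cat}
  for~$g_{k}$.  After cancellation, $Bg_{k}$ has become
  $B\,\Phi(g_{k})$.  This reduces~$k$ by one, and we repeat until $k =
  0$.
\end{proof}

If $C$ and~$C'$ have the same matrix, then so do $\Phi(C)$
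and~$\Phi(C')$.  These are equivalent by Theorem~\ref{thm:CS}, and
Lemma~\ref{lem:cat} yields part~(i) of Theorem~\ref{thm:T}.

For part~(ii), suppose that $|W| \geq 4$ and that $C$ and~$C'$ agree,
where $A \subseteq W$ is the set of ancillas.  By part~(i) we may
assume $A \neq \emptyset$.  The matrix of~$C'C^{-1}$ fixes each basis
vector in which all the wires in~$A$ are~$0$.  Since $\Phi$~is applied
entry by entry, so does the matrix~$e$ of~$\Phi(C'C^{-1})$.  Now $e$
is unitary, and it has determinant~$1$ by Lemma~\ref{lem:G}.  Hence
\[
e \in \SU\Bigl( \, \bigcup_{a \in A} J_{a} \Bigr),
\]
where $J_{a}$ is the set of basis vectors on $W \cup \{c\}$ having~$1$
on the wire~$a$.

Any two of the sets~$J_{a}$ intersect.  By Lemma~\ref{lem:gen}(ii),
$e$~is therefore a product of elements of the groups~$\SU(J_{a})$.  An
element of~$\SU(J_{a})$ is a matrix of determinant~$1$ on the other
$|W| \geq 4$ wires, controlled by~$a$.  By Lemma~\ref{lem:G}, it is a
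product of Clifford+$\CS$ gates controlled by~$a$.  Consequently
$e$~is the matrix of a product~$E$ of null
circuits~\ref{rule:control}, each having its distinguished wire
in~$A$.

By Theorem~\ref{thm:CS}, $\Phi(C')$ is equivalent to~$E\,\Phi(C)$.  In
the circuit $B \, E \, \Phi(C) \, B^{-1}$, the factors of~$E$ can be
deleted one at a time from the left, since $B$~acts on no wire in~$A$.
Applying Lemma~\ref{lem:cat} to $C$ and to~$C'$ now proves part~(ii).

\section{Real gates}
\label{sec:real}

It remains to prove Theorem~\ref{thm:real}.  Suppose that each gate
and each rule involves at most $k$~wires.  Take a set~$W$ of
$n$~wires, where $n \geq 2k+2$, \ $n \geq 7$, and $n$~is large enough
for the Toffoli gate to be the matrix of a circuit.  For $I \subseteq
W$, let $\SO(I)$ be the real special orthogonal group of the space
with basis~$\{0,1\}^{I}$.  Let $\Spin(W) \to \SO(W)$ be the connected
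double cover.

If $I$ is a non-empty proper subset of~$W$, then the embedding $\SO(I)
\to \SO(W)$ is the direct sum of an even number of copies of the
standard representation.  It therefore induces the zero map into
$\pi_{1}(\SO(W)) = \Z/2\Z$, and lifts to a unique continuous
homomorphism $\lambda_{I} \colon \SO(I) \to \Spin(W)$.  By uniqueness,
these lifts are compatible with inclusions.

Let $g$ be a gate placed on the set of wires~$I$.  For any $j \notin
I$ it defines an element of $\SO(I \cup \{j\})$, and we put
$\lambda(g) = \lambda_{I \cup \{j\}}(g)$.  This is independent of~$j$,
because $I \cup \{j,j'\}$ is a proper subset of~$W$.  Extend~$\lambda$
multiplicatively to circuits.

An application of a rule, or an interchange of two gates, involves a
set~$I$ of at most $2k$~wires.  For $j \notin I$, the set $I \cup
\{j\}$ is a proper subset of~$W$, and $\lambda$~agrees with the
homomorphism $\lambda_{I \cup \{j\}}$ on every gate concerned.  Hence
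equivalent circuits have the same image under~$\lambda$.

By~\cite[Corollary~7.4]{Barenco}, the NOT gate with $n-2$ controls and
one idle wire is a product of Toffoli gates on~$W$.  Let $C$ be a
circuit with this matrix.  It interchanges two disjoint pairs of basis
vectors, so it is a rotation through the angle~$\pi$ in a plane.  Both
lifts of such a rotation to~$\Spin(W)$ have square~$-1$.  Thus the
circuit~$CC$ has the identity as its matrix, but $\lambda(CC) = -1$.
It is not equivalent to the empty circuit, and the rules are not
complete.  This proves Theorem~\ref{thm:real}.

\end{document}
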